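# Implosion on Prescribed Curves, Surfaces and Cantor Sets for the Compressible Euler Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the three-dimensional compressible Euler equations that implode on a prescribed set at their first singular time. For all adiabatic exponents outside a countable set, this can be any non-empty compact subset of any smooth closed curve. The initial density and temperature are strictly positive, and the flow may be isentropic. If the temperature is allowed to vanish on a surface, then for every $\gamma>1$ the density and pressure can blow up on any non-empty compact subset of any smooth closed surface. The data are constant outside a ball and no symmetry is assumed. The proof places a self-similar flow in each normal cross-section, with its own length scale and blow-up time. The main step is a solvability theorem for the linearisation about that flow, which needs no information on its unstable modes.

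## 1 Introduction

The density $\rho$, velocity $u$ and pressure $p$ of a smooth flow of an ideal gas in $\mathbb R^3$ satisfy
$$D_t\rho+\rho\operatorname{div}u=0,\qquad \rho D_tu+\nabla p=0,\qquad D_t(p/\rho^\gamma)=0,\tag{1.1}$$
where $D_t=\partial_t+u\cdot\nabla$ and $\gamma>1$. We say that a solution *implodes* at a point if $\rho$ and $p$ become unbounded in every neighbourhood of that point. This paper asks which sets can be the implosion set of a solution at its first singular time.

Imploding shock waves go back to Guderley [8]. Implosion from smooth data was first established by Merle, Raphaël, Rodnianski and Szeftel [13, 14], in two and three dimensions and for $\gamma$ outside a countable set. Buckmaster, Cao-Labora and Gómez-Serrano [2] found three-dimensional profiles for all $\gamma>1$. Later work allows non-radial perturbations [3], swirl [6] and small entropy variations [15]. Chen, Shkoller and Vicol [7] constructed non-isentropic implosions in one, two and three dimensions whose sound speed vanishes at the centre.

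These solutions implode at a single point. Adding dummy variables gives a straight line or a plane, but the data are then no longer localised. The closest result to ours is due to Chen [5], who used axial symmetry to obtain implosion and vorticity blow-up on a round circle. We know of no earlier example on another curve, on a closed surface in $\mathbb R^3$, or on a set of fractional dimension.

Blow-up sets can be prescribed for focusing semilinear wave equations [4, 9]. There the singularity is driven by an ordinary differential equation and wave propagation is of lower order. In an implosion, sound propagation is of leading order.

**Theorem 1.1 (Main Theorem: Informal statement).** *Let $K\subset\mathbb R^3$ be non-empty and compact.*

1. *If $K$ lies on a smooth closed curve and $\gamma$ avoids the exceptional set of [13], then a smooth solution with positive density and temperature implodes exactly on $K$.*
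2. *If $K$ lies on a smooth closed surface and $\gamma>1$, the same holds for a solution with positive density whose temperature vanishes only on a material surface.*

*In both cases the solution stays smooth away from $K$, up to and including the singular time.*

Thus every knot occurs as an implosion set. Every Hausdorff dimension in $[0,1]$ occurs in the first case, and every dimension in $[0,2]$ in the second.

### 1.1 Scaling and the Cross-Sectional Problem

We describe the gas by diffeomorphisms $y(t,\cdot)$ of $\mathbb R^3$ and a smooth function $\sigma(X)$ that encodes the entropy. Put
$$J=\det\nabla_Xy,\qquad \rho=J^{-1},\qquad u=\partial_ty,\qquad p=\sigma^2J^{-\gamma}/\gamma.$$
Then (1.1) reduces to
$$E[y]:=\partial_t^2y+J(\nabla_Xy)^{-T}\nabla_Xp=0.\tag{1.2}$$

Let $k=2$ for curves and $k=1$ for surfaces. In a cross-section we use a label $a\in\mathbb R^k$ and the time to blow-up $\tau$. We take $\sigma_*=1$ if $k=2$ and $\sigma_*=a$ if $k=1$. The $k$-dimensional version of (1.2) for $x=Y(\tau,a)$ is
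$$\partial_\tau^2Y+J_0\nabla_xp_0=0,\tag{1.3}$$
where $F=\nabla_aY$, $J_0=\det F$, $p_0=\sigma_*^2J_0^{-\gamma}/\gamma$ and $\nabla_x=F^{-T}\nabla_a$.

We use two scalings of this problem. The first replaces $(Y,\sigma_*)$ by $(\ell Y,\ell^{1+k(\gamma-1)/2}\sigma_*)$. It will absorb the variation of the entropy between cross-sections. The second gives the self-similar ansatz
$$Y(\lambda\tau,\lambda^\delta a)=\lambda^bY(\tau,a).\tag{1.4}$$
Then $J_0$ is homogeneous of degree $\beta=k(b-\delta)$ and $p_0$ of degree $2b-2-\beta$. Consistency requires
$$\beta=\frac{2(1-b)}{\gamma-1}\quad(k=2),\qquad \beta=\frac2{\gamma+1}\quad(k=1).$$
One exponent remains free in each case, and it is constrained by regularity.

### 1.2 Selection of the Profiles by Smoothness

**Definition 1.2.** We call $\gamma>1$ *admissible* if the planar Euler equations with $p=\rho^\gamma/\gamma$ have a solution, for $\tau=-t>0$, with velocity and sound speed
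$$u=(\omega(s)-b)\frac x\tau,\qquad c=\tau^{b-1}C(s),\qquad s=\frac{|x|^2}{\tau^{2b}},$$
where $\omega,C\in C^\infty([0,\infty))$, $C>0$, and:

- (a) $\frac12<b<1$ and $\beta<1$;
- (b) $\sqrt s\,\omega-C$ has exactly one zero $s_*$, which is simple;
- (c) $\omega\to b$ and $C/\sqrt s\to0$ as $s\to\infty$.

By [13], every $\gamma>1$ outside a countable set is admissible. The properties above are collected in [5, §2.2]. Property (a) follows from the range $1<1/b<1+(1+\sqrt{2/(\gamma-1)})^{-2}$. The description of the exceptional set in [13] relies on a numerical check that a certain analytic function is not identically zero. We use only Definition 1.2.

For $k=1$ we use a profile of the kind found in [7], and we include a short construction. The method is to let the entropy degenerate at the origin, fix the exponent by an even-integer condition there, and keep the flow supersonic elsewhere. It was used for the Euler–Poisson system by Alexander, Hadžić and Schrecker [1].

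Write $\mathcal M=([0,\infty)\times\mathbb R^k)\setminus\{0\}$.

**Lemma 1.3 (The profiles).** *Let $k=2$ and $\gamma$ be admissible, or let $k=1$ and $\gamma>1$. There is a solution $Y\in C^\infty(\mathcal M)$ of (1.3)–(1.4), of the form $Y=R(\tau,|a|)\,a/|a|$, with $R>0$ and $\partial_{|a|}R>0$ for $a\ne0$, and $J_0>0$ on $\mathcal M$. Its exponents satisfy*
$$0<\delta<b,\qquad \tfrac12<b<2,\qquad 0<\beta<1,\qquad 2b-2-\beta<0.$$
*Moreover, $b<1$ if $k=2$ and $b>1$ if $k=1$.*

*Proof.* We use the following elementary fact. Suppose $\varsigma\,d\mathbf v/d\varsigma=\mathbf v+O(|\mathbf v|^2)$, with analytic right-hand side, and $\mathbf v\to0$ as $\varsigma\to0^+$. Then $\mathbf v/\varsigma$ is bounded and solves a regular equation, so it extends smoothly to $\varsigma=0$. If a component of $\mathbf v$ is positive and its zero set is invariant, that component of $\mathbf v/\varsigma$ has a positive limit.

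*Case $k=2$.* Put $v=b-\omega$, $\hat C=C/\sqrt s$ and $Z_\pm=2\hat C/(\gamma-1)\pm v$. The Euler equations read
$$(b-v\mp\hat C)\,2s\partial_sZ_\pm=(v\pm\hat C-1)Z_\pm+v\hat C.$$
The fact above, with $\varsigma=\tau|x|^{-1/b}$, shows that $u$ and $c$ are smooth on $\mathcal M$ and that $c>0$ there.

Let $\delta=b-\beta/2>0$, $r=|x|$ and $m=\int_0^r\rho\,r'dr'$. Conservation of mass and homogeneity give $2\delta m=\rho r(\tau u\cdot x/r+br)$. Hence $m$ is smooth and positive for $r>0$, $\tau\ge0$. The map $(\tau,x)\mapsto(\tau,\sqrt{2m}\,x/r)$ is therefore a diffeomorphism of $\mathcal M$. Its inverse defines $Y$.

*Case $k=1$.* Let $Q_0=\gamma(\gamma-1)/(\gamma+1)^2$ and take $\sqrt{Q_0}<\delta<\gamma/(\gamma+1)$. Then $b=\delta+\beta$ satisfies all the stated inequalities. With $\eta=a/\tau^\delta$, we set
$$J_0=\tau^\beta Q(\eta)^{-\beta/2},\qquad \partial_\tau Y=\frac{aJ_0v(\eta)}{\tau},\qquad Y=\frac{aJ_0(v+\delta)}b.$$
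These formulas are consistent, and (1.3) holds, provided that
$$\eta Q'=-\frac{2QH}{\beta\delta},\qquad \eta v'=\beta-v-H\Big(1+\frac v\delta\Big),\qquad H=\delta\,\frac{(b-1)(\beta-v)+\frac2\gamma(Q_0-Q)}{\delta^2-Q}.$$

Linearise at $(Q_0,\beta)$ in the variables $(Q_0-Q,\beta-v)$. The matrix has negative determinant and positive off-diagonal entries. Its trace tends to $+\infty$ as $\delta\downarrow\sqrt{Q_0}$. We may therefore choose $\delta$ so that its positive eigenvalue is an even integer $2m$. One branch of the unstable manifold enters the rectangle
$$0<Q<Q_0,\qquad -\delta<v<\beta.$$
This orbit is analytic in $\eta^{2m}$ near $0$, so it defines smooth even functions $Q$ and $v$.

In the rectangle we have $Q<\delta^2$ and $H\ge2(Q_0-Q)/(\gamma\delta)>0$. Also $\eta v'<0$ at $v=\beta$ and $\eta v'>0$ at $v=-\delta$. Thus the orbit is global and $Q$ decreases to $0$. Since
$$\eta v'=-\frac v\delta\Big(1-\frac{(b-1)v}\delta\Big)+O(Q),\qquad (b-1)\beta<\delta,$$
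we also have $v\to0$. The fact above applies to $(v,\sqrt Q)$ with $\varsigma=\tau|a|^{-1/\delta}$. It gives smoothness of $Y$ and positivity of $J_0$ on $\mathcal M$. ∎

### 1.3 Main Theorem and Methodology

Let $\Gamma\subset\mathbb R^3$ be a smooth compact embedded submanifold without boundary, of codimension $k$. Let $\sigma\in C^\infty(\mathbb R^3)$ equal $1$ outside a compact set. We assume one of the following:

- **(C)** $k=2$, $\gamma$ is admissible and $\sigma>0$.
- **(S)** $k=1$, $\gamma>1$, the zero set of $\sigma$ is $\Gamma$, and $\nabla\sigma\neq0$ on $\Gamma$.

For $x$ near $\Gamma$, let $z(x)$ be the nearest point of $\Gamma$. We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

**Theorem 1.4 (Main Theorem).** *Assume (C) or (S), and let $K\subset\Gamma$ be non-empty and compact. There exist $t_0>0$, a smooth function $T\ge0$ on $\Gamma$ with zero set $K$, and a smooth solution of (1.2) on $[-t_0,0)\times\mathbb R^3$ with the following properties. Set*
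$$d(t,x)=|t|+T(z(x))+\operatorname{dist}(x,\Gamma)^{1/b}$$
*in a fixed tubular neighbourhood of $\Gamma$, and $d=1$ outside it.*

1. *The fields $(\rho,u,p)$ equal $(1,0,1/\gamma)$ outside a fixed ball. They extend smoothly to $([-t_0,0]\times\mathbb R^3)\setminus(\{0\}\times K)$.*
2. *Everywhere, $\rho\asymp d^{-\beta}$ and $|u|+\sqrt{p/\rho}\lesssim d^{\,b-1}$.*
3. *For each $z\in K$ there are points $x(t)\to z$ at which $p\asymp|t|^{2b-2-\beta}\to\infty$ and $|u|\asymp|t|^{b-1}$ as $t\to0^-$.*
4. *In case (C) with $\sigma\equiv1$, the solution can be chosen so that $|\operatorname{curl}u|\gtrsim\rho$ wherever $d$ is small.*

**Remark 1.5.** The velocity blows up on $K$ in case (C) and stays bounded in case (S). We make no claim of stability. We also do not know whether a smooth flow with positive temperature can implode on a surface.

The first approximation places the profile in the cross-section through $z\in\Gamma$, with blow-up time $T(z)$. Differentiating along $\Gamma$ then produces the operator $(\partial T)\partial_\tau$. We choose $T$ so flat on $K$ that this costs only an arbitrarily small power of $\tau$. The curvature of $\Gamma$ and the coupling between cross-sections then become lower-order errors.

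In Section 2 we show that every such error can be removed by a correction that is smooth at the centre, across the sonic cone and up to $\tau=0$. An eigenvalue of the linearised operator only produces powers of a logarithm. In Section 3 we sum the corrections, leaving an error that vanishes to infinite order on $\{0\}\times K$. In Section 4 we remove this error by solving backwards from the singular time.

The backward compactness argument goes back to Merle [12], and is combined with a high-order ansatz in [4]. Successive corrections in a similarity variable appear in [10]. The treatment of resonances by residues is standard in singular analysis [11].

## 2 The Linearised Problem

In this section $D_t=-\partial_\tau$ at fixed $a$, and $\nabla$ and $\operatorname{div}$ refer to $x=Y(\tau,a)$. The linearisation of (1.3) is
$$L\zeta=\partial_\tau^2\zeta+J_0\big[(\operatorname{div}\zeta)\nabla p_0-(\nabla\zeta)^T\nabla p_0-\gamma\nabla(p_0\operatorname{div}\zeta)\big],\tag{2.1}$$
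where $(\nabla\zeta)_{ij}=\partial_j\zeta_i$.

Let $\mathcal H^\mu$ be the space of $f\in C^\infty(\mathcal M)$ that are annihilated by some power of $\tau\partial_\tau+\delta a\cdot\nabla_a-\mu$. If $k=2$, we also require that $f$ have finitely many angular Fourier modes. We measure the distance to the singularity by
$$\varrho:=J_0^{1/\beta}\asymp\tau+|a|^{1/\delta}\asymp\tau+|Y|^{1/b}.$$
An element of $\mathcal H^\mu$ is a finite sum of terms $\varrho^\mu(\log\varrho)^jf_j$, with $f_j$ smooth and dilation invariant, hence bounded. Degrees add under multiplication. The operators $\partial_\tau$, $\nabla_a$ and $\nabla$ lower the degree by $1$, $\delta$ and $b$ respectively.

**Theorem 2.1 (Solvability).** *For every $\mu\in\mathbb R$, the map $L:(\mathcal H^\mu)^k\to(\mathcal H^{\mu-2})^k$ is surjective.*

### 2.1 Scalar Equations

**Lemma 2.2.** *Consider a system $x\Phi'=\mathsf A\Phi+\mathsf f$ on an interval containing $0$, with $\mathsf A,\mathsf f$ smooth in $x$ and polynomial in $\lambda\in\mathbb C$. A formal power series solution whose coefficients are rational in $\lambda$ is the Taylor series of a unique smooth solution, and this solution is meromorphic in $\lambda$.*

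*Proof.* Restrict $x$ to a compact subinterval and $\lambda$ to a disc, and take an integer $M>\sup\|\mathsf A\|$. Write $\Phi$ as its Taylor polynomial of degree $M-1$ plus $x^Mv$. The equation becomes
$$v(x)=\int_0^1s^{M-1}(\mathsf Av+\mathsf g)(sx)\,ds,$$
where $\mathsf g$ is smooth in $x$ and meromorphic in $\lambda$. This is a contraction in $C^0$. It is also a contraction in each $C^j$, if successive derivatives are given sufficiently small weights. The remaining Taylor coefficients are forced by the equation. By uniqueness, the solution does not depend on the choices made. ∎

For $k=2$, put $c^2=J_0^{1-\gamma}$ and $h=c^2/(\gamma-1)$, and define
$$\Theta\zeta=J_0\operatorname{div}(\zeta/J_0),\qquad \mathcal B\varphi=c^2\big[D_t(c^{-2}D_t\varphi)-\Theta\nabla\varphi\big].$$

**Lemma 2.3.** *The following maps are surjective for every $\mu\in\mathbb R$:*

- *(i) $\partial_\tau:\mathcal H^\mu\to\mathcal H^{\mu-1}$;*
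- *(ii) $L:\mathcal H^\mu\to\mathcal H^{\mu-2}$, if $k=1$;*
- *(iii) $\mathcal B:\mathcal H^\mu\to\mathcal H^{\mu-2}$, if $k=2$.*

*Proof. Step 1: Reduction.* Let $\mathcal T$ be one of these operators and $o$ its order. For $\tau>0$, the right-hand side is a finite sum of terms $\tau^{\mu-o}(\log\tau)^jf(\eta)$, where $\eta=a/\tau^\delta$ and $f$ is smooth. Suppose we find smooth functions $\Psi_\lambda(\eta)$, meromorphic in $\lambda$ and with the same angular modes as $f$, such that $\mathcal T(\tau^\lambda\Psi_\lambda)=\tau^{\lambda-o}f$. Then
$$\varphi=j!\operatorname*{Res}_{\lambda=\mu}\frac{\tau^\lambda\Psi_\lambda}{(\lambda-\mu)^{j+1}}$$
solves the equation for $\tau>0$ and has the required homogeneity.

Near a point with $\tau=0$ and $a\ne0$, the operator $\mathcal T$ is either $\partial_\tau$ or strictly hyperbolic with respect to $\tau$. Its coefficients and the full right-hand side are smooth up to $\tau=0$. By finite speed of propagation, the solution is smooth there too. It remains to find $\Psi_\lambda$.

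*Step 2: Proof of (i).* Write $f=\sum_{j<M}f_j+f_{\ge M}$, where $f_j$ is the Taylor term of degree $j$. For $\operatorname{Re}\lambda<\delta M$, the function
$$\Psi_\lambda=\sum_{j<M}\frac{f_j}{\lambda-\delta j}-\int_0^1s^{-\lambda-1}f_{\ge M}(s^\delta\eta)\,ds$$
solves $(\lambda-\delta\eta\cdot\nabla_\eta)\Psi_\lambda=f$ and does not depend on $M$.

*Step 3: Proof of (ii).* Here $L\zeta=\partial_\tau^2\zeta-\partial_a(a^2J_0^{-\gamma-1}\partial_a\zeta)$, so we must solve
$$(\lambda-\delta\eta\partial_\eta)(\lambda-1-\delta\eta\partial_\eta)\Psi-(\eta^2Q\Psi')'=f.$$
Since $Q<\delta^2$, the only singular point is $\eta=0$. The $j$th Taylor coefficient of $\Psi$ is obtained by dividing by $(\lambda-\delta j)(\lambda-1-\delta j)-Q_0j(j+1)$, which is a non-zero polynomial in $\lambda$. Lemma 2.2 applies to $(\Psi,\eta\Psi')$.

*Step 4: Proof of (iii).* We use the similarity variable $\xi=x/\tau^b$ and $s=|\xi|^2$. We may assume $f=P(\xi)g(s)$, where $P$ is a homogeneous harmonic polynomial of degree $m$ and $g\in C^\infty([0,\infty))$. We have
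$$\mathcal B=D_t^2-c^2\Delta+(\gamma-1)(\operatorname{div}u)D_t-\nabla h\cdot\nabla,\qquad D_t(\tau^\lambda\Psi)=\tau^{\lambda-1}(\omega\,\xi\cdot\nabla_\xi-\lambda)\Psi.$$
The ansatz $\Psi=P(\xi)\Phi(s)$ therefore gives
$$4s(s\omega^2-C^2)\Phi''+\big[s(\alpha_1-4\lambda\omega)-4(m+1)C^2\big]\Phi'+(\lambda^2+\alpha_2\lambda+\alpha_3)\Phi=g,\tag{2.2}$$
with real smooth functions $\alpha_i(s)$ that do not depend on $\lambda$.

The leading coefficient has simple zeros at $0$ and $s_*$, is negative between them, and vanishes nowhere else. At either zero, the value of $\Phi$ is free and determines the remaining Taylor coefficients. At $0$ the divisors are $-4C(0)^2(j+1)(j+m+1)$. At $s_*$ they are non-constant affine functions of $\lambda$, because $\omega(s_*)>0$.

Lemma 2.2, applied to $(\Phi,\Phi')$, gives meromorphic particular solutions on $[0,s_*)$ and on $(0,\infty)$. It also gives homogeneous solutions $\Phi^0$ and $\Phi^*$ on these intervals, with $\Phi^0(0)=\Phi^*(s_*)=1$. The particular solutions can be matched at $s_*/2$, meromorphically in $\lambda$, unless the Wronskian of $\Phi^0$ and $\Phi^*$ vanishes for all $\lambda$.

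Suppose that it does, and take $\lambda$ real, very negative and not a pole. Then $\Phi=\Phi^0$ extends to a smooth real homogeneous solution on $[0,s_*]$, which has a positive maximum. We evaluate (2.2) at a point where the maximum is attained.

- At an interior point, the first term is non-negative, the second vanishes and the third is positive.
- At $s=0$, the equation gives $\Phi'(0)>0$.
- At $s=s_*$, the coefficient of $\Phi'$ is positive, so $\Phi'(s_*)<0$.

Each case is a contradiction. ∎

### 2.2 Proof of the Solvability Theorem

The case $k=1$ is Lemma 2.3(ii), so let $k=2$. The matrix $S=\nabla u$ is symmetric, and differentiating $D_tu=-\nabla h$ gives $D_tS+S^2=-\nabla^2h$. Hence (2.1) can be written as
$$L\zeta=D_t^2\zeta-(\nabla\zeta)^T\nabla h-\nabla(c^2\operatorname{div}\zeta)=(D_t+S)(D_t-S)\zeta-\nabla(c^2\Theta\zeta).\tag{2.3}$$
Since $D_tF=SF$, for any vector field $v$ we have
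$$(D_t-S)(Fv)=FD_tv,\qquad (D_t+S)(F^{-T}v)=F^{-T}D_tv,\qquad \Theta(Fv)=\operatorname{div}_av,\tag{2.4}$$
the last by the Piola identity. It follows that $(D_t+S)\nabla=\nabla D_t$ and $D_t\Theta=\Theta(D_t-S)$. It also follows that equations for $D_t\pm S$ can be solved by Lemma 2.3(i).

Given $f\in(\mathcal H^{\mu-2})^2$, we solve in turn
$$(D_t+S)g=f,\qquad \mathcal B\varphi=c^2\Theta g,\qquad (D_t-S)\zeta=g+\nabla\varphi,$$
with $g$, $\varphi$ and $\zeta$ of degrees $\mu-1$, $\mu+b-1$ and $\mu$. Then $e=\Theta\zeta-c^{-2}D_t\varphi\in\mathcal H^{\mu-b}$ satisfies $D_te=0$, so it is a smooth function of $a$ alone.

The field $v(a)=a\int_0^1e(sa)s\,ds$ has degree $\mu-b+\delta$ and satisfies $\operatorname{div}_av=e$. Replacing $\zeta$ by $\zeta-Fv$ makes $e=0$ and leaves $(D_t-S)\zeta$ unchanged. Now (2.3) gives $L\zeta=f+\nabla D_t\varphi-\nabla D_t\varphi=f$. ∎

## 3 The Approximate Solution

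### 3.1 Expansions Along $\Gamma$

The normal bundle of $\Gamma$ is trivial in both cases. Fix an orthonormal normal frame $e=(e_1,\dots,e_k)$ and tubular coordinates $X=z+a\cdot e(z)$, with $z\in\Gamma$ and $|a|\le2a_0$. Write
$$dX=j(a,z)\,da\,dz,\qquad \sigma=\sigma_0(z)\sigma_*(a)\sigma_1(a,z),$$
where $j=\sigma_1=1$ at $a=0$. In case (S) we orient $e_1$ so that $\sigma_0>0$. The length scale of the cross-section through $z$ is
$$\ell(z)=\sigma_0(z)^{2/(2+k(\gamma-1))}.$$

Choose a smooth function $g\ge0$ on $\Gamma$ with zero set $K$, and let $T$ be a small positive multiple of $\exp(-1/g)$. Every derivative of $T$ is $O(T^{1-\varepsilon})$ for every $\varepsilon\in(0,1)$. From now on,
$$\tau=T(z)-t.$$
Functions on $\mathcal M$ thereby become functions on $\mathcal D=\{-t_1\le t<0,\ |a|\le a_0,\ z\in\Gamma\}$. We take $a_0$, $T$ and $t_1$ small enough that $\varrho\le1$ on $\mathcal D$. Derivatives $\partial_z$ along $\Gamma$ are taken at fixed $(t,a)$.

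Set $\kappa=\min\{\delta,1-\beta\}$. Let $\mathcal I^m\subset C^\infty(\Gamma)$ be the ideal generated by products of $m$ derivatives of $T$ of arbitrary orders, with $\mathcal I^0=C^\infty(\Gamma)$. We use three classes of smooth functions on $\mathcal D$.

- $\mathcal S^\nu$ consists of finite sums of terms $A(z)f(\tau,a)$ with $A\in\mathcal I^m$, $f\in\mathcal H^\mu$ and $m+\mu\ge\nu$.
- $\mathcal O^\nu$ consists of the functions satisfying $|\partial_t^i\partial_a^\alpha\partial_z^{\alpha'}f|\lesssim\varrho^{\nu-i-\delta|\alpha|-\varepsilon}$ for all indices and all $\varepsilon>0$.
- $\mathcal A^\nu$ consists of the functions $f$ for which there are $f_n\in\mathcal S^{\nu+n\kappa}$ with $f-\sum_{0\le n<M}f_n\in\mathcal O^{\nu+M\kappa}$ for all $M$.

**Lemma 3.1.** *These classes decrease as $\nu$ increases, and $\mathcal S^\nu\subset\mathcal A^\nu\subset\mathcal O^\nu$. Orders add under multiplication. The operators $\partial_t$, $\nabla_a$, $\nabla_x$ and $\partial_z$ lower the order by $1$, $\delta$, $b$ and $0$ respectively. If $f$ has components in $\mathcal A^\kappa$ and $\Psi(z,\cdot)$ is a smooth family of functions on a compact convex set containing $0$ and the range of $f$, then $\Psi(z,f)-\Psi(z,0)\in\mathcal A^\kappa$.*

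*Proof.* Since $T\le\tau\lesssim\varrho$, elements of $\mathcal I^m$ are $O(\varrho^{m-\varepsilon})$. In the identity
$$\partial_z(Af)=(\partial_zA)f+A(\partial_zT)\partial_\tau f,$$
the last term gains one in $m$ and loses one in $\mu$. So $\partial_z$ preserves $\mathcal S^\nu$, which gives $\mathcal S^\nu\subset\mathcal O^\nu$. The remaining claims follow from the Leibniz rule and Taylor's formula. ∎

### 3.2 Removal of the Error to Infinite Order

We look for a solution of the form
$$y=z+\ell(z)\big(Y\cdot e+\zeta\big),\qquad \zeta:\mathcal D\to\mathbb R^3.\tag{3.1}$$
Locally on $\Gamma$, complete $e$ to an orthonormal frame, and let $\partial_z$ denote differentiation along its tangential vectors. In this frame, the Jacobian of $(a,z)\mapsto y$ is
$$(I+B)\operatorname{diag}(\ell F,I),\qquad B=\Big[\ \nabla_x\zeta\ \Big|\ \partial_z\big(\ell(Y\cdot e+\zeta)\big)\ \Big].$$
Hence $J=\ell^kJ_0\det(I+B)/j$. The gradient in physical space, denoted by $\nabla$ from now on, is
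$$\nabla f=(I+B)^{-T}\big(\ell^{-1}\nabla_xf,\ \partial_zf\big).\tag{3.2}$$
By the choice of $\ell$, we have $p=\ell^{2-k}P$ with $P=p_0\sigma_1^2j^\gamma\det(I+B)^{-\gamma}$. Therefore
$$\mathcal R(\zeta):=\frac{E[y]}\ell=\partial_\tau^2(Y\cdot e+\zeta)+\frac{J_0\det(I+B)}j(I+B)^{-T}\Big(\nabla_xP,\ \ell^{k-1}\partial_z(\ell^{2-k}P)\Big).\tag{3.3}$$

Since $Y$ vanishes at $a=0$, we have $|Y|+\varrho|\partial_\tau Y|\lesssim|a|\varrho^{b-\delta}$. Also $|\partial_zT|\lesssim\varrho^{1-b+\delta}$. Thus $B=O(|a|)$ when $\zeta=0$. After decreasing $a_0$, $T$ and $t_1$, we may assume that on $\mathcal D$
$$\|B\|\le\tfrac14\ \text{ when }\zeta=0,\qquad \ell|Y|\le|a|.\tag{3.4}$$

Let $\hat L$ act as $L$ on the normal components of $\zeta$ and as $\partial_\tau^2$ on its tangential part.

**Lemma 3.2.** *We have $\mathcal R(0)\in\mathcal A^{b-2+\kappa}$. Let $\zeta\in\mathcal A^{b+\kappa}$ and $\zeta'\in\mathcal A^\mu$ with $\mu\ge b+\kappa$, and suppose $\|B\|\le\frac12$ for both $\zeta$ and $\zeta+\zeta'$. Then*
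$$\mathcal R(\zeta+\zeta')-\mathcal R(\zeta)-\hat L\zeta'\in\mathcal A^{\mu-2+\kappa}.$$

*Proof.* The quantities $B$, $j-1$ and $\sigma_1-1$ lie in $\mathcal A^\kappa$. In (3.3), the entry containing $\partial_z$ has order higher by $b\ge\kappa$ than the entry containing $\nabla_x$. The first claim now follows from (1.3).

The increment $B'$ of $B$ equals $[\nabla_x\zeta'\,|\,0]\in\mathcal A^{\mu-b}$ modulo $\mathcal A^\mu$. By Lemma 3.1, for smooth $\Psi$,
$$\Psi(B+B')-\Psi(B)-D\Psi(0)[\nabla_x\zeta'\,|\,0]\in\mathcal A^{\mu-b+\kappa}.$$
Let $\zeta'_\perp$ be the normal part of $\zeta'$. The trace of $[\nabla_x\zeta'\,|\,0]$ is $\operatorname{div}_x\zeta'_\perp$, and its transpose maps $(\nabla_xp_0,0)$ to $((\nabla_x\zeta'_\perp)^T\nabla_xp_0,0)$. Modulo $\mathcal A^{\mu-2+\kappa}$, the variations of $\det(I+B)$, $(I+B)^{-T}$ and $P$ in (3.3) therefore give the three bracketed terms of (2.1), applied to $\zeta'_\perp$. ∎

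**Proposition 3.3.** *There are smooth diffeomorphisms $\bar y(t,\cdot)$ of $\mathbb R^3$, for $-t_1\le t<0$, equal to the identity outside the tube $|a|\le a_0$, with the following properties. For $|a|\le a_0/2$, the map $\bar y$ has the form (3.1) with $\zeta\in\mathcal A^{b+\kappa}$ and $\|B\|\le\frac12$, and*
$$E[\bar y]\in\bigcap_\nu\mathcal O^\nu,\qquad d(t,\bar y)\asymp\varrho.$$
*Outside any region $\{\varrho<\varepsilon\}$, all derivatives of $\bar y$ and of its inverse are bounded, and $d(t,\bar y)\asymp1$.*

*Proof. Step 1: The corrections.* Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$, and fix a small $\varepsilon_0>0$. We construct $\zeta_n\in\mathcal S^{b+n\kappa}$ and $\varepsilon_n\downarrow0$ so that
$$\zeta^{(n)}=\sum_{i=1}^n\chi(\varrho/\varepsilon_i)\zeta_i\quad\text{satisfies}\quad \mathcal R(\zeta^{(n)})\in\mathcal A^{b-2+(n+1)\kappa}.$$
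Lemma 3.2 gives the case $n=0$.

For $n\geq1$, let $f\in\mathcal S^{b-2+n\kappa}$ be the first term in an expansion of $\mathcal R(\zeta^{(n-1)})$. The operator $\hat L$ commutes with multiplication by functions of $z$. Theorem 2.1 and Lemma 2.3(i) therefore give $\zeta_n\in\mathcal S^{b+n\kappa}$ with $\hat L\zeta_n=-f$. The cut-off changes $\zeta_n$ only by an element of $\bigcap_\nu\mathcal O^\nu$.

The functions $\chi(\varrho/\varepsilon)$ are bounded in $\mathcal O^0$ uniformly in $\varepsilon$. We can thus choose $\varepsilon_n$ so that $\{\varrho\le\varepsilon_n\}\subset\{|a|<a_0/4\}$ and
$$\big|\partial_t^i\partial_a^\alpha\partial_z^{\alpha'}\big(\chi(\varrho/\varepsilon_n)\zeta_n\big)\big|\le\varepsilon_02^{-n}\varrho^{b+(n-\frac12)\kappa-i-\delta|\alpha|}\quad\text{for } i+|\alpha|+|\alpha'|\le n.\tag{3.5}$$
For small $\varepsilon_0$ this keeps $\|B\|\le\frac12$, and Lemma 3.2 closes the induction.

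By (3.5), the limit $\zeta=\lim\zeta^{(n)}$ satisfies $\zeta-\zeta^{(n)}\in\mathcal A^{b+(n+1)\kappa}$ for all $n$. Lemma 3.2 then gives $\mathcal R(\zeta)\in\mathcal O^\nu$ for all $\nu$.

*Step 2: Extension to $\mathbb R^3$.* In the tube, put
$$y^0=z+\big[\chi(|a|/a_0)\,\ell Y+(1-\chi(|a|/a_0))\,a\big]\cdot e,$$
and extend $y^0$ by the identity. By (3.4), the length of the bracket has positive derivative in $|a|$. So $y^0$ is a diffeomorphism of each normal disc, and hence of $\mathbb R^3$. By (3.2) and (3.5), the map $(\ell\zeta)\circ(y^0)^{-1}$ has Lipschitz constant $O(\varepsilon_0)$. Thus $\bar y=y^0+\ell\zeta$ is a diffeomorphism. The bounds away from $\varrho=0$ follow from Lemma 1.3.

*Step 3: Comparison with $d$.* For $|a|\le a_0/2$ and $x=\bar y$, (3.5) gives
$$|z(x)-z|+\big|\operatorname{dist}(x,\Gamma)-\ell|Y|\big|\lesssim\varepsilon_0\varrho^b.$$
Since $\sqrt T$ is Lipschitz and $b>\frac12$, we obtain $T(z(x))=T(z)+O(\varepsilon_0\varrho)$. Hence $d\asymp\tau+|Y|^{1/b}\asymp\varrho$ for small $\varepsilon_0$. All other particles stay a fixed distance from $\Gamma$. ∎

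## 4 The Exact Solution

### 4.1 A Quadratic Formulation

In case (S) the usual symmetrisation of (1.1) degenerates where the temperature vanishes. We treat both cases together using the signed variables
$$q=\sigma(X)J^{-\gamma/2},\qquad w=\frac2\gamma\,qJ,$$
where $X(t,\cdot)=y(t,\cdot)^{-1}$. The Euler equations give
$$D_tu+w\nabla q=0,\quad D_tq+\frac\gamma2\,q\operatorname{div}u=0,\quad D_tw+\frac{\gamma-2}2\,w\operatorname{div}u=0,\quad D_tX=0.\tag{4.1}$$
For $U=(u,q,w,X)$ we write this as $\mathcal P_UU=0$, where $\mathcal P_U=\partial_t+\mathsf M^i(U)\partial_i$ and $\mathsf M^i$ is linear in $U$. We always solve (4.1) together with $D_tJ=J\operatorname{div}u$. This preserves the relations $w=2qJ/\gamma$, $q=\sigma(X)J^{-\gamma/2}$ and $J\det\nabla X=1$.

For $W=(W_u,W_q,W_w,W_X)$, define
$$\mathcal Q(W)=|W_u|^2+\frac{4J}{\gamma^2}W_q^2+\frac1J\Big(W_w-\frac{2(\gamma-2)}{\gamma^2}JW_q\Big)^2+|W_X|^2.$$
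When we compute $D_t\mathcal Q(W)$, the derivatives of $W$ coming from the first two squares combine to $-2w\operatorname{div}(W_qW_u)$. Those from the third square cancel. Hence
$$\big|D_t\mathcal Q(W)+2\operatorname{div}(wW_qW_u)\big|\le C\big(|\operatorname{div}u|+J^{-1/2}|\nabla w|\big)\mathcal Q(W)+2\sqrt{\mathcal Q(W)\,\mathcal Q(\mathcal P_UW)},\tag{4.2}$$
and the flux satisfies
$$|2wW_qW_u|\le|q|J^{1/2}\mathcal Q(W).\tag{4.3}$$

**Lemma 4.1.** *Smooth data $(u,q,J)$ with $J>0$, equal to $(0,1,1)$ outside a ball, give a smooth solution locally in both time directions. It can be continued as long as $\nabla(u,q,w)$ stays bounded.*

*Proof.* Let $\phi_\varepsilon$ be an even mollifier. Replace $u$ by $\phi_\varepsilon*u$ in $D_t$ and in $\operatorname{div}u$, and replace $w\nabla q$ by $\phi_\varepsilon*(w\nabla q)$. The resulting transport system is solved by iteration and preserves $w=2qJ/\gamma$.

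Convolution with $\phi_\varepsilon$ is symmetric, so the cancellations behind (4.2) persist after integration in $x$. Apply them to the derivatives of $(u,q-1,w-2/\gamma)$ of order at most $s$, where $s\ge3$. By the Moser commutator estimate, the resulting energy grows at a rate at most $C\|\nabla(u,q,w)\|_\infty$. Here $C$ depends only on $s$ and $\|\log J\|_\infty$, and the latter is controlled by $\int\|\nabla u\|_\infty dt$. These bounds are uniform in $\varepsilon$. Compactness gives the solution, and the same bounds give the continuation criterion. ∎

The constant state has sound speed $1$. By the usual domain of dependence argument, the solution equals that state outside a ball whose radius grows at unit speed.

### 4.2 Estimates Backwards from the Singular Time

Let $\bar U$, $\bar J$ and $\bar D_t$ correspond to $\bar y$, so that $\mathcal P_{\bar U}\bar U=(E[\bar y],0,0,0)$. We regard functions on $\mathcal D$ as functions of $(t,x)$ through $\bar y$.

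Let $A$ be a large constant and put $\varpi=\vartheta(\varrho+A\tau)$. Here $\vartheta\le1$ is smooth and non-decreasing, and $\vartheta(s)=s$ near $0$. We take $\vartheta$ constant beyond a value so small that $\varpi$ is constant for $|a|\ge a_0/4$. Extend $\varpi$ by this constant. Then $\varpi\asymp d$ and $\bar J\asymp\varpi^\beta$.

We use the pointwise norm
$$|W|_*=|W_u|+\varpi^{\beta/2}|W_q|+\varpi^{-\beta/2}|W_w|+|W_X|.$$
Inspection of (4.1) shows that
$$|\mathsf M^i(W)W'|_*\lesssim|W|_*|W'|_*.\tag{4.4}$$

**Lemma 4.2.** *For sufficiently large $A$, and for all $i\ge1$ and all $M$,*
$$|\nabla^i\bar U|_*+|\nabla^i\varpi|\lesssim\varpi^{1-2i},\qquad|\nabla\log\bar J|\lesssim\varpi^{-2},\qquad|\nabla^{i-1}E[\bar y]|\lesssim\varpi^M,\tag{4.5}$$
$$\bar D_t\varpi+2|\bar q|\bar J^{1/2}|\nabla\varpi|\le-1+C\varpi.\tag{4.6}$$
*Moreover, $E[\bar y]$ is supported in a fixed ball.*

*Proof.* The support statement is clear, and the bounds need checking only where $\varrho$ is small. The functions $\bar u$, $\bar q$ and $\bar w$ have orders $b-1$, $b-1-\beta/2$ and $b-1+\beta/2$. Each is a sum of exactly homogeneous terms with coefficients smooth in $z$, plus a term whose order is higher by $\kappa$. By (3.2), the same is true of their gradients, with orders lowered by $b$. Also $\nabla\bar X\in\mathcal A^{\delta-b}$, and $b-\delta<1$. This gives $|\nabla\bar U|_*\lesssim\varpi^{-1}$ with no loss of $\varepsilon$. The other bounds in (4.5) follow from $b<2$ and Proposition 3.3.

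For small $\varrho$ we have $\bar D_t\varpi=-A-\partial_\tau\varrho$, with $\partial_\tau\varrho$ bounded. Furthermore,
$$|\bar q|\bar J^{1/2}\lesssim\varrho^{b-1},\qquad|\nabla\varrho|\lesssim\varrho^{1-b},\qquad|\nabla\tau|\lesssim|\partial_zT|\lesssim\varrho^{1-b/2}.$$
The left side of (4.6) is thus at most $-A+C_1+C_1A\varrho^{b/2}$, with $C_1$ independent of $A$. We take $A=C_1+2$. ∎

**Proposition 4.3.** *For some $t_0>0$ there is a smooth solution $(U,J)$ on $[-t_0,0)\times\mathbb R^3$, arising from a solution of (1.2), such that $\frac12\le J/\bar J\le2$ and*
$$|\partial^\alpha(U-\bar U)|_*\lesssim\varpi^M\quad\text{for all }\alpha\text{ and }M.$$

*Proof.* For small $\varepsilon>0$, solve backwards from $t=-\varepsilon$ with data $(\bar U,\bar J)$, using Lemma 4.1 and transporting $X$. The difference $V=U-\bar U$ satisfies
$$\mathcal P_UV=-\mathsf M^i(V)\partial_i\bar U-(E[\bar y],0,0,0).\tag{4.7}$$
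For $s\ge5$ and $N\ge4s+2$, set
$$\mathsf e_{s,N}=\sum_{|\alpha|\le s}\varpi^{4|\alpha|-2N}\mathcal Q(\partial^\alpha V),\qquad \mathcal E_{s,N}=\int\mathsf e_{s,N}\,dx.$$
All constants below are independent of $\varepsilon$.

*Step 1: Pointwise bounds.* Assume that $\frac12\le J/\bar J\le2$. Then $\mathcal Q(W)\asymp|W|_*^2$. We apply the Sobolev inequality to the weighted components of $\varpi^{2s-N}V$ and use (4.5). This gives
$$|\partial^\alpha V|_*\le C\varpi^{N-4s}\mathcal E_{s,N}^{1/2}\qquad\text{for }|\alpha|\le s-2.\tag{4.8}$$

*Step 2: The energy inequality.* Assume in addition that
$$|\partial^\alpha V|_*\le C'\varpi^2\qquad\text{for }|\alpha|\le(s+1)/2.\tag{4.9}$$
We write $C_s$ for constants independent of $N$ and $C'$, while $C$ may depend on both.

Differentiate (4.7). In each term that is quadratic in $V$, one factor is covered by (4.9) and the other has at most $|\alpha|$ derivatives. By (4.4) and (4.5),
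$$\varpi^{2|\alpha|}|\mathcal P_U\partial^\alpha V|_*\le\Big(\frac{C_s}\varpi+C\Big)\sum_{|\alpha'|\le s}\varpi^{2|\alpha'|}|\partial^{\alpha'}V|_*+|\partial^\alpha E[\bar y]|.$$
The coefficient of $\mathcal Q(W)$ in (4.2) is also at most $C_s/\varpi+C$. By (4.6) and (4.9),
$$D_t\varpi+|q|J^{1/2}|\nabla\varpi|\le-1+C\varpi.$$

Take $W=\partial^\alpha V$ in (4.2), multiply by $\varpi^{4|\alpha|-2N}$, integrate and sum over $\alpha$. By (4.3) and the last inequality, the terms in which a derivative falls on the weight contribute at least $(2N-4s)\int\varpi^{-1}\mathsf e_{s,N}-C\mathcal E_{s,N}$. Hence
$$\frac d{dt}\mathcal E_{s,N}\ge(2N-4s-C_s)\int\frac{\mathsf e_{s,N}}\varpi\,dx-C(\mathcal E_{s,N}+1).$$
For $N$ large in terms of $s$, the first term on the right is non-negative. Since $\mathcal E_{s,N}(-\varepsilon)=0$, integrating backwards gives
$$\mathcal E_{s,N}(t)\le e^{C|t|}-1.\tag{4.10}$$

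*Step 3: The bootstrap.* Fix $s=5$ and one such $N$. Assume $\mathcal E_{5,N}\le1$ and $\frac12\le J/\bar J\le2$. Then (4.8) gives (4.9), so (4.10) holds. In addition,
$$D_t\log(J/\bar J)=\operatorname{div}V_u-V_u\cdot\nabla\log\bar J=O(1).$$
Both assumptions therefore improve strictly on $[-t_0,-\varepsilon]$, for a small $t_0$ independent of $\varepsilon$. By Lemma 4.1 the solution exists on this whole interval.

For $s\ge6$ we have $\lfloor(s+1)/2\rfloor\le s-3$, so (4.9) follows from (4.8) at level $s-1$. By induction, (4.10) holds on the same interval for every $s$ and all large $N$.

*Step 4: The limit.* By (4.8), the equations and the Arzelà–Ascoli theorem, a subsequence converges smoothly on compact subsets of $[-t_0,0)\times\mathbb R^3$ as $\varepsilon\to0$. The stated bounds and the three relations listed after (4.1) pass to the limit. The map $X(t,\cdot)$ is a local diffeomorphism equal to the identity outside a fixed ball, so it is a diffeomorphism. Its inverse solves (1.2). ∎

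### 4.3 Proof of the Main Theorem

Take the solution of Proposition 4.3, with $\rho=1/J$ and $p=q^2/\gamma$.

*Properties 1–3.* On each set $\{d\ge\varepsilon\}$, all spatial derivatives of $(\rho,u,p)$ are bounded. By (1.1), so are the time derivatives. This proves property 1.

Property 2 follows from $J\asymp\varpi^\beta\asymp d^\beta$ and the leading terms of $\bar u$ and $\bar q$.

For property 3, fix $z\in K$, so that $\tau=|t|$. The matrix $F(\tau,0)$ is a positive multiple of $\tau^{b-\delta}I$. Hence $\partial_\tau Y(1,\eta)\ne0$ and $p_0(1,\eta)>0$ for small $\eta\ne0$. Let $x(t)$ be the image under $\bar y$ of the label $(a,z)=(|t|^\delta\eta,z)$. Then $x(t)\to z$, and at these points
$$u=-|t|^{b-1}\big(\ell\,\partial_\tau Y(1,\eta)\cdot e+o(1)\big),\qquad p=|t|^{2b-2-\beta}\big(\ell^{2-k}p_0(1,\eta)+o(1)\big).$$

*Property 4.* Let $k=2$ and $\sigma\equiv1$, so that $\ell=1$. Let $\mathsf z$ be arclength along $\Gamma$, regarded as a locally defined function of the label $X$. By Ertel's theorem,
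$$\Pi=J\operatorname{curl}u\cdot\nabla(\mathsf z\circ X)$$
is constant along particle paths. It is therefore bounded where $d$ is small. For a suitable orientation, Proposition 4.3 gives
$$\Pi=j^{-1}\bar\Omega+O(\varpi),\qquad \bar\Omega=\partial_{a_1}\bar u\cdot\partial_{a_2}\bar y-\partial_{a_2}\bar u\cdot\partial_{a_1}\bar y.$$
Thus $\bar\Omega$ is bounded.

By Lemma 2.3(i) there is a radial $g_*\in\mathcal H^{1-\beta}$ with $-\partial_\tau g_*=|a|^2/|Y|^2$. Put $\zeta_*=g_*Fa^\perp$, which has degree $b+1-\beta$. In the notation of Section 2, (2.4) gives
$$(D_t-S)\zeta_*=F^{-T}a^\perp,\qquad\Theta\zeta_*=0.$$
Hence $L\zeta_*=0$.

Choose $n\ge1$ with $n\kappa\le1-\beta<(n+1)\kappa$. Repeat the construction of Proposition 3.3, keeping $\zeta_1,\dots,\zeta_{n-1}$ and replacing $\zeta_n$ by $\zeta_n+\Lambda\zeta_*\cdot e$ for a constant $\Lambda$. This changes $\zeta$ by $\Lambda\zeta_*\cdot e$ and terms of strictly higher order. At the profile, the first variation of $\bar\Omega$ in the direction $\zeta_*$ is
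$$\operatorname{curl}_a\big(F^T(D_t-S)\zeta_*\big)=\operatorname{curl}_aa^\perp=2.$$
All other changes in $\bar\Omega$ have positive order, so $\bar\Omega$ changes by $2\Lambda+o(1)$ as $\varrho\to0$.

For large $\Lambda$, the corresponding exact solution therefore has $|\Pi|\ge1$ wherever $d$ is small. Since $|\nabla(\mathsf z\circ X)|\lesssim1$ by (3.2) and Proposition 4.3, we conclude that $|\operatorname{curl}u|\gtrsim\rho$ there. ∎

## References

[1] C. Alexander, M. Hadžić, M. Schrecker, *Supersonic gravitational collapse for non-isentropic gaseous stars*, arXiv preprint (2023).

[2] T. Buckmaster, G. Cao-Labora, J. Gómez-Serrano, *Smooth imploding solutions for 3D compressible fluids*, arXiv:2208.09445.

[3] G. Cao-Labora, J. Gómez-Serrano, J. Shi, G. Staffilani, *Non-radial implosion for compressible Euler and Navier–Stokes in $\mathbb T^3$ and $\mathbb R^3$*, arXiv:2310.05325.

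[4] T. Cazenave, Y. Martel, L. Zhao, *Solutions blowing up on any given compact set for the energy subcritical wave equation*, arXiv:1812.03949.

[5] J. Chen, *Vorticity blowup in compressible Euler equations in $\mathbb R^d$, $d\ge3$*, arXiv:2408.04319.

[6] J. Chen, G. Cialdea, S. Shkoller, V. Vicol, *Vorticity blowup in 2D compressible Euler equations*, arXiv:2407.06455.

[7] J. Chen, S. Shkoller, V. Vicol, *Smooth and stable Euler implosions*, arXiv:2605.00808.

[8] G. Guderley, *Starke kugelige und zylindrische Verdichtungsstöße in der Nähe des Kugelmittelpunktes bzw. der Zylinderachse*, Luftfahrtforschung 19 (1942).

[9] S. Kichenassamy, *Control of blow-up singularities for nonlinear wave equations*, arXiv:1709.07746.

[10] J. Krieger, W. Schlag, D. Tataru, *Renormalization and blow up for charge one equivariant critical wave maps*, Invent. Math. 171 (2008).

[11] R. B. Melrose, *The Atiyah–Patodi–Singer Index Theorem*, A K Peters, 1993.

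[12] F. Merle, *Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity*, Comm. Math. Phys. 129 (1990).

[13] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On the implosion of a compressible fluid I: Smooth self-similar inviscid profiles*, Ann. of Math. 196 (2022).

[14] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On the implosion of a compressible fluid II: Singularity formation*, Ann. of Math. 196 (2022).

[15] *Implosion for the compressible Euler equations with uniformly bounded entropy*, arXiv:2612.20924.
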